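\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{warning}{Warning}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\diam}{diam}

\title[The non-relativistic limit of $P(\phi)_2$]{The non-relativistic limit of the $P(\phi)_2$ quantum field theory: Any number of particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the even $P(\phi)_2$ quantum field theories, in infinite volume and without cutoffs, converge to the Lieb--Liniger gas as the speed of light tends to infinity. The dynamics, the scattering operator and the real-time correlation functions all converge, for every number of particles and either sign of the limiting interaction. The two-particle problem was solved by Dimock in 1977. The proof carries over to operator-valued fields the two-regime picture of the non-relativistic limit developed by Hassell, Jia, Sussman and Vasy for the linear Klein--Gordon equation.
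\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Many-body quantum mechanics is expected to emerge from relativistic quantum field theory when the speed of light $c$ is large. We prove this for the $P(\phi)_2$ models. General even interactions are treated from \S\ref{sec:main} onward. This first section is expository, and concerns only the quantized cubic Klein--Gordon equation on $\R^{1,1}$,
\begin{equation}\label{eq:cubic}
(c^{-2}\partial_t^2-\partial_x^2+c^2)\varphi+4\lambda\,\wick{\varphi^3}=0,
\end{equation}
where
\begin{itemize}
\item $\lambda>0$ is fixed, and Planck's constant and the bare mass equal $1$,
\item $\varphi$ is the Wightman field constructed, for $c$ large, by Glimm, Jaffe and Spencer \cite{GJS}.
\end{itemize}
The theory has a stable particle, of mass $m=m(c)$ close to $1$. Haag--Ruelle theory gives isometries $W_c^-$ and $W_c^+$ from the Fock space $\cF=\bigoplus_N L^2_{\rm sym}(\R^N)$ onto the incoming and outgoing states of such particles. The scattering operator is $S_c=(W_c^+)^*W_c^-$.

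The expected limit is the Lieb--Liniger gas \cite{LL}, with Hamiltonian
\begin{equation}\label{eq:LL}
L_N=-\frac12\sum_{j=1}^N\partial_{x_j}^2+g\sum_{i<j}\delta(x_i-x_j),
\end{equation}
defined as a form on $H^1(\R^N)$. Here $g=3\lambda$. Its scattering operator $S$ acts on $L^2_{\rm sym}(\R^N)$ as the Fourier multiplier
\begin{equation}\label{eq:S}
S(k)=\prod_{i<j}s(|k_i-k_j|),\qquad s(q)=\frac{q-ig}{q+ig}.
\end{equation}
Let $\mathcal D_N$ be the dense set of symmetric $\psi$ such that $\hat\psi$ is smooth and compactly supported in $\{k_i\ne k_j\text{ for }i\neq j\}$. The result that is easiest to state is:

\begin{theorem}\label{thm:simple}
For the theory \eqref{eq:cubic}, $S_c\to S$ strongly on $\cF$ as $c\to\infty$. For every $N$, $\psi\in\mathcal D_N$ and $\ep>0$,
\[
\|S_c\psi-S\psi\|=O(c^{-1/2+\ep}).
\]
\end{theorem}

So, in the limit, scattering conserves the number of particles and the set of their momenta, and it factorizes into two-body collisions. Theorem \ref{thm:scat} is the general version. Theorems \ref{thm:dyn} and \ref{thm:corr} give the convergence of the dynamics and of the field itself.

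\begin{warning}
The wave packet is fixed as $c\to\infty$. Nothing is claimed about momenta comparable to $c$, and the constants depend on $N$.
\end{warning}

\begin{remark}[On the rate]
We do not expect the exponent $1/2$ to be sharp. Formally, the first correction to $g$ has size $1/c$.
\end{remark}

\subsection{Literature review}

The closest earlier works are the following.
\begin{itemize}
\item Dimock \cite{Di77} proved that two-particle phenomena in $P(\phi)_2$, in particular the two-particle scattering amplitude, converge to those of a $\delta$-potential. His method is the two-body Bethe--Salpeter equation.
\item Osterwalder--S\'en\'eor \cite{OSe} and Eckmann--Epstein--Fr\"ohlich \cite{EEF} studied the $S$-matrix at weak coupling and showed that perturbation theory is asymptotic to it. In our variables, these results concern relative momenta comparable to $c$.
\item Kormos--Mussardo--Trombettoni \cite{KMT} and Bastianello--De Luca--Mussardo \cite{BDM} obtained Lieb--Liniger models as formal limits of integrable field theories.
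\item Wreszinski--J\"akel \cite{WJ} discussed the limit for regularized Hamiltonians. Erman--Turgut \cite{ET} recently studied it for semi-relativistic bosons with contact interactions.
\end{itemize}
We know of no earlier proof that the dynamics or the scattering of three or more particles in $P(\phi)_2$ has a non-relativistic limit.

Our strategy comes from a different subject. Hassell, Jia, Sussman and Vasy \cite{HJSV1,HJSV2} analyze the classical linear Klein--Gordon equation with variable coefficients. They show that its non-relativistic limit is governed by two model problems, living in different regions of spacetime phase space. We use that idea, though not their pseudodifferential calculi.

\subsection{Natural units}\label{subsec:natural}

Put $h=1/c$ and
\begin{equation}\label{eq:scale}
\varphi(t,x)=c^{1/2}\phi(c^2t,cx).
\end{equation}
Then \eqref{eq:cubic} becomes $(\partial_t^2-\partial_x^2+1)\phi+4h\lambda\wick{\phi^3}=0$. In these natural units the coupling tends to zero, and the field is locally almost free. But the particles now have speed $O(h)$, and must be followed for times of order $h^{-2}$. The expansion parameter of \eqref{eq:S} is the ratio of the coupling to the relative speed, which is not small. Every order of perturbation theory contributes to the limit.

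\subsection{Challenges with many particles}

The interacting theory does not conserve the number of particles. States of $N$ slow particles have energy near $Nmc^2$, inside the continuous spectrum generated by fewer, faster particles. After subtracting the rest energy, the Hamiltonian is not bounded below uniformly in $c$. So the usual arguments by convergence of quadratic forms or of Euclidean semigroups do not apply. We construct approximate solutions in real time instead.

\section{Main theorems and summary of methods}\label{sec:main}

Call a real polynomial \emph{admissible} if it has the form
\[
P(\phi)=p_4\phi^4+p_6\phi^6+\dots+p_{2d}\phi^{2d},\qquad d\geq 2,\quad p_{2d}>0.
\]
Fix such a $P$, and take $g=3p_4$ in \eqref{eq:LL} and \eqref{eq:S}. If $d\geq3$, then $g$ can have either sign. Let $\cH,\Omega,H,\phi$ be the Hilbert space, vacuum, Hamiltonian and field of the theory with bare mass $1$ and interaction $h\,\wick{P(\phi)}$. The laboratory field is \eqref{eq:scale}, and the laboratory Hamiltonian is $c^2H$. We write
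\[
H_N=c^2(H-Nm),\qquad \omega(\xi)=(m^2+\xi^2)^{1/2},\qquad \la\xi\ra=(1+|\xi|^2)^{1/2}.
\]
Throughout, $h=1/c$ is small. Implicit constants are independent of $h$.

\subsection{Phase-space methods}\label{subsec:methods}

Let $(\tau,\xi)$ be energy and momentum in natural units. Following \cite{HJSV2}, we distinguish two regimes.
\begin{enumerate}
\item[(I)] The \emph{parabolic} regime $\tau\mp m=O(h^2)$, $\xi=O(h)$. Here the model problem is \eqref{eq:LL}.
\item[(II)] The \emph{natural} regime, where $(\tau,\xi)$ varies on the scale $1$. Here the model problem is the free Klein--Gordon field.
\end{enumerate}
The particles propagate in regime (I), but each collision probes regime (II). As in \cite{HJSV2}, the two signs of the energy are separated by a cutoff in \emph{spacetime} frequency.

For a field $\Phi$ and a symbol $b\in C_c^\infty(\R^2)$, write
\[
\Phi(t,x)=\int e^{it\tau-ix\xi}\tilde\Phi(\tau,\xi)\,d\tau\,d\xi,\qquad
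\Phi[b](x)=\int e^{-ix\xi}b(\tau,\xi)\tilde\Phi(\tau,\xi)\,d\tau\,d\xi .
\]
The operator $\Phi[b](x)$ is the field smeared with a Schwartz function. Its energy-momentum transfer lies in $\operatorname{supp}b$, and $[H,\Phi[b]]=\Phi[\tau b]$.

Fix $\eta=1/100$ and a real $\chi\in C_c^\infty((-1,1))$ equal to $1$ on $[-1/2,1/2]$. From now on,
\begin{equation}\label{eq:B}
b(\tau,\xi)=\sqrt{2\tau}\,\chi\Big(\frac{\tau-\la\xi\ra}{\eta}\Big)\chi(\xi),\qquad B=\phi[b].
\end{equation}
A wavefunction $\psi$ on $\R^N$ determines a state of the field by
\[
J\psi=\frac1{\sqrt{N!}}\int\psi(x)B(x_1)\cdots B(x_N)\Omega\,dx .
\]
For $\psi$ given in laboratory variables, put $\psi_\natural(x)=h^{N/2}\psi(hx)$ and $J_c\psi=J\psi_\natural$.

We will see that $J$ intertwines $H$ with the free motion of particles of mass $m$, up to terms localized at collisions. These terms are computed in the free theory. The result is an effective $N$-body Hamiltonian whose model operator in regime (I) is $L_N$.

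\subsection{Main results}

\begin{theorem}[Dynamics]\label{thm:dyn}
Let $N\geq1$. The maps $J_c:L^2_{\rm sym}(\R^N)\to\cH$ are uniformly bounded, and $\|J_c\psi\|\to\|\psi\|$. For $\ep>0$, $\psi\in D(L_N^2)$ and $t\in\R$,
\[
\|e^{-itH_N}J_c\psi-J_ce^{-itL_N}\psi\|\le C_{P,N,\ep}\,\la t\ra\,c^{-1/2+\ep}\big(\|\psi\|+\|L_N^2\psi\|\big).
\]
In particular, the left side tends to $0$ for every $\psi\in L^2_{\rm sym}$, locally uniformly in $t$.
\end{theorem}

\begin{theorem}[Scattering]\label{thm:scat}
For $N\geq1$, $\psi\in\mathcal D_N$ and $\ep>0$,
\[
\|W_c^-\psi-W_c^+S\psi\|=O(c^{-1/2+\ep}).
\]
Consequently $S_c\to S$ strongly on $\cF$.
\end{theorem}

Asymptotic completeness is not assumed. Applying the contraction $(W_c^+)^*$ gives Theorem \ref{thm:simple}.

Let $a^*(u),a(u)$ be the creation and annihilation operators on $\cF$, and let $L=\bigoplus L_N$. For a Schwartz function $f(t,x)$, set
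\[
\Psi^*(f)=\int e^{itL}a^*(f(t,\cdot))e^{-itL}\,dt,\qquad
\Psi_c^*(f)=\sqrt2\int e^{-imc^2t}f(t,x)\varphi(t,x)\,dt\,dx .
\]
Let $\Psi(f),\Psi_c(f)$ be their formal adjoints. Thus $\Psi$ is the quantum nonlinear Schr\"odinger field.

\begin{theorem}[Correlation functions]\label{thm:corr}
Let $f_1,\dots,f_n$ have Fourier transforms in $C_c^\infty(\R^2)$, and let each $\sharp_j$ be either a star or no star. Then, with $\Omega_\cF$ the Fock vacuum,
\[
\lim_{c\to\infty}\la\Omega,\Psi_c^{\sharp_1}(f_1)\cdots\Psi_c^{\sharp_n}(f_n)\Omega\ra
=\la\Omega_\cF,\Psi^{\sharp_1}(f_1)\cdots\Psi^{\sharp_n}(f_n)\Omega_\cF\ra .
\]
\end{theorem}

\subsection{Facts from constructive field theory}\label{subsec:facts}

Let $\Phi_k=\wick{\phi^k}$ for $1\le k\le\deg P$, and let $\Xi=\wick{P'(\phi)}$. Wick ordering refers to the free field of mass $1$. For each admissible $P$ there is $h_0>0$ such that the following hold for $h\in[0,h_0]$, with constants independent of $h$. The value $h=0$ is the free field.

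\begin{enumerate}
\item[(F1)] \cite{GJS,Sc} The infinite-volume Euclidean measure exists and is translation invariant and reflection positive. The $\Phi_k$ are mutually local Wightman fields on its Osterwalder--Schrader space $\cH$. Their Schwinger functions at times $\theta_1<\dots<\theta_n$ are their Wightman functions at $t_j=i\theta_j$. The field equation $(\partial_t^2-\partial_x^2+1)\phi+h\Xi=0$ holds.

\item[(F2)] \cite{GJS} The vacuum is unique. The mass spectrum in $[0,3/2]$ is $\{0,m\}$, where $m\to1$ as $h\to0$. The eigenspace $\cH_1$ of mass $m$ is irreducible under the Poincar\'e group.

\item[(F3)] \cite{DG,GJS,GJS73} Consider Euclidean variables $A_i=\Phi_{k_i}(f_i)$, where $|f_i|\le1$ and $f_i$ is supported in a unit lattice square $\Delta_i$. Put $n(\Delta)=\sum_{i:\Delta_i=\Delta}k_i$. Then
\[
|\la A_1\cdots A_n\ra|\le C^n\prod_\Delta n(\Delta)!.
\]

\item[(F4)] \cite{Di74,EMS,EEF} The cumulants of such variables are smooth in $h\in[0,h_0]$. For some $\gamma_n>0$,
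\begin{gather*}
|\la A_1;\dots;A_n\ra|\le C_ne^{-\gamma_n\diam(\Delta_1\cup\dots\cup\Delta_n)},\\
\partial_h\la A_1;\dots;A_n\ra=-\sum_\Delta\la A_1;\dots;A_n;\wick{P(\phi)}(1_\Delta)\ra .
\end{gather*}

\item[(F5)] \cite{GJ72}, \cite[Ch.~19]{GJ} If $u$ is real and supported in a unit interval, the time-zero field obeys $\pm\phi(0,u)\le C\|u\|_\infty(H+1)$.
\end{enumerate}

The uniformity in (F5) follows from (F3). Indeed, expanding the exponential gives $\la\exp\phi(1_{[0,T]}\otimes u)\ra\le 2^T$ for integer $T$ and small $\|u\|_\infty$, and the Feynman--Kac formula turns this into (F5). We use (F5) only for Theorem \ref{thm:corr}. The Haag--Ruelle theorem is recalled in \S\ref{sec:scat}.

\subsection{Example}

Take $P=\phi^6-\phi^4$, so that $g=-3$. For each $N\geq2$, the operator $L_N$ has McGuire's bound clusters \cite{Mc},
\[
\psi(x)=f(x_1+\dots+x_N)\exp\Big(\frac g2\sum_{i<j}|x_i-x_j|\Big),
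\]
with binding energy $g^2N(N^2-1)/24$. For Schwartz $f$ these lie in $D(L_N^2)$. By Theorem \ref{thm:dyn}, the field theory has clusters of every size, which persist for laboratory times $c^{\alpha}$ for any $\alpha<1/2$. For $N\geq4$ this is so even though decay into fewer particles is energetically allowed.

\subsection{Open problems}

\begin{itemize}
\item \emph{Does the limit hold at positive density?} This would need estimates uniform in $N$.
\item \emph{For $g<0$, do the scattering channels containing bound clusters converge?} Theorem \ref{thm:scat} treats collisions of individual particles.
\end{itemize}

\subsection{Outline}

Section \ref{sec:natural} treats the natural regime and derives the effective Hamiltonian. Section \ref{sec:Cauchy} treats the parabolic regime and proves Theorem \ref{thm:dyn}. Theorems \ref{thm:scat} and \ref{thm:corr} are proved in \S\ref{sec:scat} and \S\ref{sec:corr}. Appendix \ref{app} converts (F3) and (F4) into the real-time estimate used in \S\ref{sec:natural}.

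\section{Estimates on the natural scale}\label{sec:natural}

All variables in this section are natural ones. A \emph{cutoff field} is a finite sum $\sum_k\Phi_k[b_k]$ with symbols $b_k\in C_c^\infty$ supported in $|\xi|\le1$. It is a \emph{creation field} if the symbols are also supported in $\tau>0$. The adjoint of a cutoff field is a cutoff field.

When we differentiate in $h$ or change the interaction, the symbols are held fixed. All estimates are uniform for symbols in bounded subsets of $C_c^\infty$.

\subsection{Products of creation fields}

\begin{proposition}\label{prop:cluster}
Let $A_1,\dots,A_n$ be cutoff fields. The truncated vacuum expectation $W^T(x)$ of $A_1(x_1)\cdots A_n(x_n)$ is $C^2$ in $h\in[0,h_0]$. For every $M$,
\[
|\partial_h^rW^T(x)|\le C_M\la\diam\{x_1,\dots,x_n\}\ra^{-M},\qquad r=0,1,2.
\]
Moreover, $\partial_hW^T|_{h=0}$ is additive and positively homogeneous in the interaction polynomial.
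\end{proposition}

This is close to results in \cite{EEF}. We prove the form stated here in Appendix \ref{app}.

Fix any $M\geq4$. For a set $I$ of indices, let $w_I(x)=\la\diam\{x_i:i\in I\}\ra^{-M}$.

\begin{lemma}\label{lem:Schur}
Let $G(x,y)$ be the vacuum expectation of a product, in any fixed order, of creation fields $A_1(y_1),\dots,A_n(y_n)$ and adjoints $A_1'(x_1)^*,\dots,A'_{n'}(x_{n'})^*$ of creation fields.
\begin{enumerate}
\item[(a)] For $r\le2$, $\partial_h^rG$ is the kernel of a uniformly bounded operator $L^2(\R^n)\to L^2(\R^{n'})$.
\item[(b)] Suppose that the factors indexed by $I=\{i_1,\dots,i_l\}$ occur as a nested commutator $[\cdots[A_{i_1},A_{i_2}],\dots,A_{i_l}]$. Then (a) still holds after dividing $G$ by $w_I(y)$. The same may be done simultaneously in the $x$ variables.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand $G$ as a sum, over partitions of the factors, of products of truncated functions. By time translation invariance, a block contributes only if its total energy transfer can vanish. So every block contains at least one $x$ and one $y$. By Proposition \ref{prop:cluster}, each block decays rapidly in its diameter, as do its $h$-derivatives. Schur's test gives (a).

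For (b), consider a partition in which $I$ is not contained in one block. Let $i_j$ be the first index outside the block of $i_1$. Placing $A_{i_j}$ to the left or to the right of the preceding commutator induces the same order on each block, so these terms cancel. In the remaining partitions, the block containing $I$ supplies any power of $w_I$.
\end{proof}

In the free theory, $B(x)=(2\pi)^{-1/2}\int e^{-ix\xi}\chi(\xi)\alpha^*(\xi)\,d\xi$, where $\alpha^*(\xi)$ is the usual creation operator. Lemma \ref{lem:Schur} therefore shows that $J$ is uniformly bounded on $L^2(\R^N)$, and that
\begin{equation}\label{eq:isom}
\|J\psi\|^2=\|\operatorname{Sym}\chi^{\otimes N}\hat\psi\|^2+O(h)\|\psi\|^2 .
\end{equation}
This proves the first assertion of Theorem \ref{thm:dyn}. The range of $J$ lies in the spectral subspace $\{H\le2N\}$. The identities below thus extend from Schwartz functions to $L^2$ by continuity.

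A vector which vanishes in the free theory has norm $O(h^{1/2})$ by Lemma \ref{lem:Schur}. That would be just too weak for us. Positivity improves it to $O(h)$.

\begin{lemma}\label{lem:null}
Let $X$ be a creation field at a point, or a finite sum of expressions $\int\psi(x)A_1(x_1)\cdots A_n(x_n)\,dx$ with creation fields $A_j$ and $\psi\in L^2$. Put $\cN(h)=\|X\Omega\|^2$. If $\cN(0)=0$, then $\cN(h)\le h^2\sup|\cN''|$.
\end{lemma}

\begin{proof}
It suffices to show $\cN'(0)=0$. Keep $X$ fixed. For admissible $Q$ with $\deg Q\geq\deg P$, let $\ell(Q)$ be the value of $\cN'(0)$ in the theory with interaction $hQ$. Since $\cN\geq0$ and $\cN(0)=0$, we have $\ell(Q)\geq0$.

For every $s>0$, the polynomial $\phi^{2d+2}-sP$ is admissible. Proposition \ref{prop:cluster} gives
\[
\ell(\phi^{2d+2})=\ell(\phi^{2d+2}-sP)+s\,\ell(P)\geq s\,\ell(P).
\]
Letting $s\to\infty$ yields $\ell(P)=0$.
\end{proof}

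\subsection{The collision expansion}

By (F2), $B(x)\Omega\in\cH_1$. The field equation reads $(\tau^2-\xi^2-1)\tilde\phi=h\tilde\Xi$, so
\[
(m^2-1)B(0)\Omega=h\,\Xi[b](0)\Omega .
\]
In the free theory $\Xi[b](0)\Omega=0$, since $\Xi$ creates at least three particles from the vacuum, while $\tau<2$ on $\operatorname{supp}b$. Lemma \ref{lem:null} gives $\|\Xi[b](0)\Omega\|=O(h)$. Also $\|B(0)\Omega\|$ has a nonzero limit. Hence
\begin{equation}\label{eq:mass}
m=1+O(h^2).
\end{equation}

Define $\Lambda$ by $h\Lambda=\phi[(\tau-\omega)b]$. Since $B(x)\Omega\in\cH_1$, we have exactly
\begin{equation}\label{eq:kill}
\Lambda(x)\Omega=0 .
\end{equation}
Writing $\tau-\omega=(\tau^2-\omega^2)/(\tau+\omega)$ and using the field equation,
\begin{equation}\label{eq:Lambda}
\Lambda=\Xi\Big[\frac b{\tau+\omega}\Big]+\frac{1-m^2}h\,\phi\Big[\frac b{\tau+\omega}\Big]=\Lambda^0+h\Lambda^1.
\end{equation}
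Here $\Lambda^0=\Xi[b_0]$ with $b_0=b/(\tau+\la\xi\ra)$. By \eqref{eq:mass}, $\Lambda^1$ is a creation field with uniformly bounded symbols.

We now use the commutator argument of Haag--Ruelle theory \cite{Ru,He}. For $I=\{i_1<\dots<i_n\}\subset\{1,\dots,N\}$, put
\begin{gather*}
\Lambda_I=[\cdots[\Lambda(x_{i_1}),B(x_{i_2})],\dots,B(x_{i_n})],\\
T_I\psi=\frac1{\sqrt{N!}}\int\psi(x)\Big(\prod_{j\notin I}B(x_j)\Big)\Lambda_I\,\Omega\,dx,
\end{gather*}
with the product in increasing order of $j$.

\begin{lemma}\label{lem:collision}
We have
\[
HJ-J\sum_{j}\omega(D_j)=h\sum_{|I|\geq2}T_I,\qquad \|T_I\psi\|\lesssim\|w_I\psi\|.
\]
\end{lemma}

\begin{proof}
Commute $H$ through the product defining $J$. The left side is obtained by replacing one factor $B(x_i)$ with $h\Lambda(x_i)$ and summing over $i$. Move $\Lambda(x_i)$, and each commutator it generates, to the right using $AB=BA+[A,B]$. This produces each $T_I$ with $\min I=i$ exactly once. The terms with $|I|=1$ vanish by \eqref{eq:kill}. The bound follows from \eqref{eq:Lambda} and Lemma \ref{lem:Schur}(b).
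\end{proof}

\subsection{The effective Hamiltonian}

Let $e(\xi)=\sum_j(\la\xi_j\ra-1)$. Call $\psi$ \emph{slow} if $\hat\psi$ is supported in $\{e\le2\eta\}$. Note that $e(\xi)\le3\eta$ implies $|\xi_j|<1/4$ for all $j$.

For $n=2,3$, define $u_n\in C_c^\infty(\R^{2n})$ by
\[
u_n(\xi',\xi)=\frac{\sqrt{2\pi}\,P^{(2n)}(0)}{n!}\;b_0\big(\la\xi_1\ra+e(\xi')-e(\xi),\xi_1\big)\prod_{l=2}^n\frac{\chi(\xi_l)}{\sqrt{4\pi\la\xi_l\ra}}\prod_{l=1}^n\frac1{\sqrt{4\pi\la\xi'_l\ra}} .
\]
Since $b_0(1,0)=2^{-1/2}$ and $P^{(4)}(0)=8g$,
\begin{equation}\label{eq:u}
u_2(0,0)=\frac g{2\pi},\qquad |e(\xi')-e(\xi)|\le\eta\ \text{ on }\operatorname{supp}u_n .
\end{equation}
For $|I|=n$, let $U_I$ act on the variables in $I$ with Fourier kernel $\delta(\sum\xi_l'-\sum\xi_l)\,u_n(\xi',\xi)$. Its kernel in position space decays rapidly in all differences of its $2n$ arguments. So
\begin{equation}\label{eq:Ubound}
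\|U_I\psi\|\lesssim\|w_I\psi\|.
\end{equation}

\begin{proposition}\label{prop:TI}
If $|I|\in\{2,3\}$ and $\psi$ is slow, then $\|T_I\psi-JU_I\psi\|\lesssim h\|w_I\psi\|$.
\end{proposition}

\begin{proof}
Define $T_I^0$ using $\Lambda^0$ in place of $\Lambda$. By \eqref{eq:Lambda} and Lemma \ref{lem:Schur}, $\|(T_I-T_I^0)\psi\|\lesssim h\|w_I\psi\|$.

Hold $\psi$ fixed and put $\cN(h)=\|T_I^0\psi-JU_I\psi\|^2$. All symbols in this expression are independent of $h$. Lemma \ref{lem:Schur} and \eqref{eq:Ubound} give $|\cN''|\lesssim\|w_I\psi\|^2$. By Lemma \ref{lem:null}, it remains to show that $T_I^0\psi=JU_I\psi$ in the free theory.

Label the variables in $I$ by $1,\dots,n$. In the free theory, for any polynomial $Q$,
\[
[\wick{Q(\phi)}(t,x),\alpha^*(\xi)]=\frac{e^{-it\la\xi\ra+ix\xi}}{\sqrt{4\pi\la\xi\ra}}\,\wick{Q'(\phi)}(t,x).
\]
The $n-1$ commutators thus turn $\Xi$ into $\wick{P^{(n)}(\phi)}$. Moreover,
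\[
\wick{P^{(n)}(\phi)}(t,x)\Omega=\sum_{r}\frac{P^{(n+r)}(0)}{r!}\int\prod_{l=1}^r\frac{e^{it\la\xi_l'\ra-ix\xi_l'}}{\sqrt{4\pi\la\xi_l'\ra}}\alpha^*(\xi_l')\,\Omega\,d\xi' .
\]
In the $r$th term, the symbol $b_0$ is evaluated at
\[
\tau=\sum_{l\le r}\la\xi_l'\ra-\sum_{l=2}^n\la\xi_l\ra,\qquad \xi_1=\sum_{l\le r}\xi_l'-\sum_{l=2}^n\xi_l .
\]
Integration in $x_1$ gives $\sqrt{2\pi}$ times the Fourier transform of $\psi$ at this $\xi_1$. So the collision conserves momentum, and conserves energy up to $\eta$.

The incoming energy lies in $[n,n+2\eta]$, which forces $1\le r\le n$. Since $P$ is even, $r\equiv n\pmod2$. The case $n=3$, $r=1$ is impossible, because one particle with momentum below $3/4$ has energy below $2$. Hence $r=n$, and the coefficient of this term is $u_n$. Finally, all outgoing momenta satisfy $\chi(\xi'_l)=1$, so the resulting vector is $JU_I\psi$.
\end{proof}

For $|I|\geq4$ the number of particles can change in the collision. Those terms will simply be estimated.

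\section{Asymptotics for the Cauchy problem}\label{sec:Cauchy}

We return to laboratory variables, with momenta $k=\xi/h$. Write $\|\cdot\|_s$ for the norm of $H^s(\R^N)$, and fix $\ep\in(0,1/10)$. Call $\psi$ slow if $\psi_\natural$ is slow.

Write $L_N=K+V$ with $K=|D|^2/2$. The operator $V$ is a sum over pairs of operators with Fourier kernel $(g/2\pi)\delta(k_i'+k_j'-k_i-k_j)$. The effective Hamiltonian is $K_h+V_h$, where
\[
K_h=h^{-2}\sum_j\big(\omega(hD_j)-m\big),\qquad V_h=\sum_{|I|=2,3}V_{I}.
\]
Here $V_I$ is $h^{-1}U_I$ in laboratory variables. For $|I|=n$, its Fourier kernel is
\[
h^{n-2}\,\delta\Big(\sum_{I}k_l'-\sum_Ik_l\Big)\,u_n(hk_I',hk_I).
\]

\begin{proposition}\label{prop:eff}
For slow $\psi$,
\[
\|H_NJ_c\psi-J_c(K_h+V_h)\psi\|\lesssim h^{1/2}\|\psi\|_{3/2+\ep}.
\]
\end{proposition}

\begin{proof}
The weight $w_I$ decreases as $I$ grows. By Lemma \ref{lem:collision} and Proposition \ref{prop:TI}, the left side is therefore at most a constant times
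\[
\sum_{|I|=2}\|w_I(x/h)\psi\|+h^{-1}\sum_{|I|=4}\|w_I(x/h)\psi\|.
\]
Apply the trace theorem on the planes of codimension $|I|-1$ on which the differences of the $x_i$, $i\in I$, are constant. Integrating over these differences gives
\[
\|w_I(x/h)\psi\|\lesssim h^{(|I|-1)/2}\|\psi\|_{(|I|-1)/2+\ep}.
\]
Both sums are thus $O(h^{1/2})\|\psi\|_{3/2+\ep}$.
\end{proof}

\subsection{Proof sketch}

One would like to insert $e^{-itL_N}\psi$ into Proposition \ref{prop:eff}. But Lieb--Liniger wavefunctions have kinks at collisions, so their Fourier tails reach the natural scale. Simply cutting off these tails leaves too large an error. We solve this error away with the free resolvent $(K_h+1)^{-1}$. The correction plays the part of the free Klein--Gordon term added for irregular forcing in \cite[\S4.2]{HJSV2}.

\subsection{Details}

\begin{lemma}\label{lem:fiber}
Let $A$ have Fourier kernel
\[
\kappa(k',k)\,\delta\Big(\sum_Ik_l'-\sum_Ik_l\Big)\prod_{j\notin I}\delta(k_j'-k_j),\qquad|\kappa|\le\la k'\ra^\beta\la k\ra^\beta .
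\]
If $\sigma>(|I|-1)/2$, then $\|A\psi\|_{-\sigma-\beta}\lesssim\|\psi\|_{\sigma+\beta}$.
\end{lemma}

\begin{proof}
The operator acts separately on parallel affine subspaces of dimension $|I|-1$ in momentum space. The integral of $\la k\ra^{-2\sigma}$ over such a subspace is uniformly bounded. Apply the Cauchy--Schwarz inequality on each of them.
\end{proof}

In particular $V:H^{1/2+\ep}\to H^{-1/2-\ep}$. Since $K\psi=L_N\psi-V\psi$ and the form domain is $H^1$,
\begin{equation}\label{eq:dom}
\|\psi\|_{3/2-\ep}\lesssim\|\psi\|+\|L_N\psi\|,\qquad\psi\in D(L_N).
\end{equation}

Let $\Pi$ be the Fourier multiplier given by the indicator of $\{e(hk)\le\eta\}$. Set
\[
R=\Pi(K+V)-(K_h+V_h)\Pi,\qquad Z=(K_h+1)^{-1}R,\qquad Y=\Pi+Z .
\]
By \eqref{eq:u}, the functions $Z\psi$ and $Y\psi$ are slow.

\begin{lemma}\label{lem:Z}
$\|Z\psi\|_{1/2+\ep}\lesssim h^{1-2\ep}\|\psi\|_{3/2-\ep}$.
\end{lemma}

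\begin{proof}
For $|k|\lesssim1/h$, the symbol $K_h(k)+1$ is comparable to $\la k\ra^2$. So it suffices to show that $R:H^{3/2-\ep}\to H^{-3/2+\ep}$ has norm $O(h^{1-2\ep})$. There are three kinds of term.
\begin{itemize}
\item \emph{Kinetic.} On the support of $\Pi$, \eqref{eq:mass} gives
\[
|K_h(k)-K(k)|\lesssim h^2\la k\ra^4\lesssim h^{1-2\ep}\la k\ra^{3-2\ep}.
\]
\item \emph{Two-body.} The kernel is as in Lemma \ref{lem:fiber}, with
\[
\kappa=\frac g{2\pi}\Pi(k')-u_2(hk'_I,hk_I)\Pi(k).
\]
By \eqref{eq:u}, $|\kappa|\lesssim\min\{1,h|k|+h|k'|\}\lesssim(h\la k\ra\la k'\ra)^{1-2\ep}$. Apply the lemma with $\sigma=1/2+\ep$ and $\beta=1-2\ep$.
\item \emph{Three-body.} Here $|\kappa|\lesssim h$. Apply the lemma with $\sigma=3/2-\ep$ and $\beta=0$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dyn}]
Slow functions have frequencies $O(1/h)$, and $1-\Pi$ is supported where $|k|\gtrsim1/h$. So Lemma \ref{lem:Z} gives
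\begin{equation}\label{eq:Y}
\|Y\psi\|_{3/2+\ep}\lesssim h^{-2\ep}\|\psi\|_{3/2-\ep},\qquad\|Y\psi-\psi\|\lesssim h^{1-2\ep}\|\psi\|_{3/2-\ep}.
\end{equation}

If $f$ is slow, then $V_hf$ also has frequencies $O(1/h)$. Apply Lemma \ref{lem:fiber} with $\sigma=1/2+\ep$ to the two-body terms and with $\sigma=1+\ep$ to the three-body terms. This yields
\begin{equation}\label{eq:Vh}
\|V_hf\|\lesssim h^{-1/2-\ep}\|f\|_{1/2+\ep}+h\cdot h^{-1-\ep}\|f\|_{1+\ep}\lesssim h^{-1/2-\ep}\|f\|_{1/2+\ep}.
\end{equation}

The definitions give $(K_h+V_h)\Pi=\Pi L_N-R$ and $K_hZ=R-Z$. Hence, on $D(L_N^2)$,
\[
(K_h+V_h)Y-YL_N=V_hZ-Z(L_N+1).
\]
Estimate the right side by \eqref{eq:Vh}, Lemma \ref{lem:Z} and \eqref{eq:dom}. Then apply Proposition \ref{prop:eff} to $Y\psi$, using \eqref{eq:Y}. We obtain
\[
\|H_NJ_cY\psi-J_cYL_N\psi\|\lesssim h^{1/2-3\ep}\big(\|\psi\|+\|L_N^2\psi\|\big).
\]
The right side is unchanged when $\psi$ is replaced by $e^{-itL_N}\psi$. It therefore bounds the $t$-derivative of $e^{itH_N}J_cYe^{-itL_N}\psi$. Integrate in $t$, and remove $Y$ at both endpoints using \eqref{eq:Y}. As $\ep$ is arbitrary, this is the stated estimate. The last assertion follows by density.
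\end{proof}

\section{Asymptotics for the scattering problem}\label{sec:scat}

Theorem \ref{thm:dyn} reaches times that are a small power of $c$. We show that by then the particles have separated, in both theories.

Recall first the construction of $W_c^\pm$. By the K\"all\'en--Lehmann representation, there is a constant $z>0$ such that $\|Ju\|=z\|u\|$ for all slow $u\in L^2(\R)$. The standard identification of $L^2(\R)$ with $\cH_1$ sends such $u$ to $z^{-1}Ju$. By \eqref{eq:isom}, $z=1+O(h)$. The Haag--Ruelle theorem \cite{Ru,He}, which applies by (F1) and (F2), provides isometries $W_c^\pm:\cF\to\cH$ with
\begin{equation}\label{eq:HR}
W_c^\pm\psi=z^{-N}\lim_{t\to\pm\infty}e^{itH_N}J_ce^{-itK_h}\psi
\end{equation}
whenever $\psi$ is a symmetrized product of slow Schwartz functions with disjoint Fourier supports. Since $J_c$ is bounded, \eqref{eq:HR} extends to the closed span of these products. This span contains any given $\psi\in\mathcal D_N$ once $c$ is large.

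\begin{lemma}\label{lem:tail}
For $\psi\in\mathcal D_N$, $T\geq1$ and every $M\geq 4$,
\[
\|W_c^\pm\psi-e^{\pm iTH_N}J_ce^{\mp iTK_h}\psi\|\le C_{\psi,M}\big(h+h^{-1}T^{1-M}\big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:collision} and the inequality $w_I(x/h)\le w_I(x)$,
\[
\Big\|\frac d{dt}e^{itH_N}J_ce^{-itK_h}\psi\Big\|\lesssim h^{-1}\sum_{i<j}\|\la x_i-x_j\ra^{-M}e^{-itK_h}\psi\|.
\]
The symbols $K_h$ converge to $K$ in $C^\infty$ near $\operatorname{supp}\hat\psi$. So $|\partial_iK_h-\partial_jK_h|\geq2\delta$ there, for some $\delta>0$ independent of $h$. By non-stationary phase, the $L^2$ norm of $e^{-itK_h}\psi$ on $\{|x_i-x_j|\le\delta|t|\}$ is $O(|t|^{-\infty})$, uniformly in $h$. On the complement, the weight is $O(|t|^{-M})$. Integrate over $\pm t\geq T$, and use \eqref{eq:HR} and $z=1+O(h)$.
\end{proof}

The next lemma is the Bethe ansatz \cite{LL,Mc}, written for wave packets.

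\begin{lemma}\label{lem:Bethe}
Let $\psi_-\in\mathcal D_N$ and $\psi_+=S\psi_-\in\mathcal D_N$. There is $v\in D(L_N^2)$ such that
\[
\|e^{-itL_N}v-e^{-itK}\psi_\pm\|=O(|t|^{-\infty})\qquad\text{as }t\to\pm\infty .
\]
\end{lemma}

\begin{proof}
Put
\[
A(k)=\hat\psi_-(k)\prod_{i<j:\ k_i<k_j}s(k_j-k_i)\in C_c^\infty(\R^N).
\]
On the sector $x_1<\dots<x_N$, define
\[
v(t,x)=(2\pi)^{-N/2}\int e^{ik\cdot x-it|k|^2/2}A(k)\,dk,
\]
and extend $v(t,\cdot)$ symmetrically.

Since $(iq-g)s(q)=iq+g$, the function $(i(k_{j+1}-k_j)-g)A(k)$ is odd under the exchange of $k_j$ and $k_{j+1}$. Hence $(\partial_{j+1}-\partial_j)v=gv$ on the face $x_j=x_{j+1}$. This is the boundary condition for $L_N$. The same holds with $A$ multiplied by any power of $|k|^2$. So $v=v(0)$ lies in $D(L_N^2)$, and $v(t)=e^{-itL_N}v$.

We have $A=\hat\psi_-$ on the chamber $k_1>\dots>k_N$. On each other chamber there is a $j$ with $k_{j+1}-k_j\geq\delta>0$ on the support. For $t<0$ and $x$ in the sector, the gradient $x-tk$ of the phase then has size $\gtrsim|t|+|x|$. Non-stationary phase gives the claim as $t\to-\infty$. The claim as $t\to+\infty$ follows in the same way, because $A=\hat\psi_+$ on the chamber $k_1<\dots<k_N$.
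\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scat}]
Take $\psi_-=\psi$ and $T=h^{-\ep}$. Since $K_h-K=O(h^2)$ on $\operatorname{supp}\hat\psi_\pm$, Lemma \ref{lem:Bethe} gives
\[
e^{\mp iTK_h}\psi_\pm=e^{\mp iTL_N}v+O(h).
\]
Apply Lemma \ref{lem:tail} with $\ep(M-1)\geq2$, and then Theorem \ref{thm:dyn}. For both signs,
\[
W_c^\pm\psi_\pm=e^{\pm iTH_N}J_ce^{\mp iTL_N}v+O(h)=J_cv+O(h^{1/2-2\ep}).
\]
Subtracting proves the estimate. Strong convergence follows because $\|S_c\|\le1$, and the vacuum and the spaces $\mathcal D_N$ span a dense subspace of $\cF$.
\end{proof}

\section{Asymptotics for the correlation functions}\label{sec:corr}

Write $B(u)=\int u(x)B(x)\,dx$ and $B_c(u)=B(u_\natural)$. We need to apply these operators to error terms. The following bound uses an argument of Buchholz \cite{Bu}.

\begin{lemma}\label{lem:energy}
For each $E$, the operators $B(u)1_{H\le E}$ and $B(u)^*1_{H\le E}$ have norm at most $C_E\|u\|_{L^2}$.
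\end{lemma}

\begin{proof}
Commuting a spacetime-smeared field with $H$ differentiates its test function. So (F5) implies that $\phi(f)1_{H\le E}$ and $\phi(f)\phi(f')1_{H\le E}$ are bounded in terms of Schwartz seminorms of $f,f'$, uniformly in $h$. Cutting off the tails of the test functions and using locality,
\[
\|[B(x)^*,B(y)]1_{H\le E}\|\le C_E\la x-y\ra^{-2}.
\]
Hence $\|[B(u)^*,B(u)]1_{H\le E}\|\le C_E\|u\|^2$.

Let $\beta(E)=\|B(u)1_{H\le E}\|$. The operator $B(u)^*$ lowers the energy by at least $1/2$, so $\|B(u)^*1_{H\le E}\|\le\beta(E-1/2)$. The commutator bound then gives
\[
\beta(E)^2\le\beta(E-1/2)^2+C_E\|u\|^2.
\]
Since $\beta(E)=0$ for $E<0$, induction finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
For vectors $\Theta_c\in\cH$ and $\psi\in L^2_{\rm sym}(\R^N)$, write $\Theta_c\sim\psi$ if $\|\Theta_c-J_c\psi\|\to0$ and the $H$-spectral supports of the $\Theta_c$ are uniformly bounded. Thus $\Omega\sim\Omega_\cF$. We claim that $\Theta_c\sim\psi$ implies
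\begin{equation}\label{eq:three}
e^{-itH_N}\Theta_c\sim e^{-itL_N}\psi,\qquad B_c(u)\Theta_c\sim a^*(u)\psi,\qquad B_c(u)^*\Theta_c\sim a(u)\psi .
\end{equation}

The first relation is Theorem \ref{thm:dyn}. For the others, Lemma \ref{lem:energy} lets us assume $\Theta_c=J_c\psi$. Expand the squared norm of the difference of the two sides. Each term is a kernel as in Lemma \ref{lem:Schur}, paired with functions whose $L^2$ norms do not depend on $c$. The squared norm is therefore within $O(h)$ of its value in the free theory. There, up to a unitary dilation, $J_c\psi=\chi(hD)^{\otimes N}\psi$ and $B_c(u)=a^*(\chi(hD)u)$. So the free value tends to zero, which proves \eqref{eq:three}.

Now suppose that $\check f(\sigma,k)=\int e^{it\sigma-ixk}f\,dt\,dx$ is compactly supported. For large $c$, we have $b=\sqrt{2\tau}$ on the support of $\check f(c^2(\tau-m),c\xi)$. Hence
\[
\Psi_c^*(f)=\int e^{-imc^2t}e^{ic^2tH}B_c(f_c(t,\cdot))e^{-ic^2tH}\,dt,\qquad \check f_c=(m+h^2\sigma)^{-1/2}\check f .
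\]
Here $f_c\to f$ in Schwartz space. By Lemma \ref{lem:energy}, we may replace $f_c$ by $f$ in the correlation function, at a cost $o(1)$.

For any $N$, the integrand then equals $e^{itH_{N+1}}B_c(f(t,\cdot))e^{-itH_N}$. Starting from $\Omega$, apply \eqref{eq:three} repeatedly. Since $\la\Omega,J_c\psi\ra=0$ when $N\geq1$, the integrand of the $n$-fold time integral converges pointwise to its Lieb--Liniger counterpart. By Lemma \ref{lem:energy} it is dominated by $C\prod_j\|f_j(t_j,\cdot)\|_{L^2}$, which is integrable.
\end{proof}

\appendix

\section{From Euclidean to real time}\label{app}

We prove Proposition \ref{prop:cluster}. By multilinearity, take $A_j=\Phi_{k_j}[b_j]$. Because the symbols have compact support, we never need to continue all the way to real times.

For a Euclidean point $\zeta=(\theta,x)$, let $E_j(\zeta)$ be $\Phi_{k_j}$ integrated over the unit square centered at $\zeta$. For $j=n+1,n+2$, define $E_j$ in the same way from $\wick{P(\phi)}$. Put
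\[
\cS(\zeta_1,\dots,\zeta_l)=\la E_1(\zeta_1);\dots;E_l(\zeta_l)\ra.
\]
Each square meets at most four lattice squares, so (F3) and (F4) apply. In particular, for $r\le2$,
\begin{equation}\label{eq:deriv}
\partial_h^r\cS(\zeta_1,\dots,\zeta_n)=(-1)^r\int\cS(\zeta_1,\dots,\zeta_{n+r})\,d\zeta_{n+1}\cdots d\zeta_{n+r}.
\end{equation}

\subsection{Bounded transfer operators}

We use the method of multiple reflections \cite[Ch.~10]{GJ}. Let $G$ be a product of at most $n+2$ of the $E_j(\zeta_j)$, supported in a strip $0\le\theta\le T$ with $T\geq1$. Let $F$ be a polynomial in Wick powers with bounded test functions, compactly supported at positive times. Write $[F]$ for its class in $\cH$ and $F_T$ for its time translate. Define $\hat G[F]=[GF_T]$.

The formal adjoint of $\hat G$ is obtained by reflecting $G$ within the strip. Iterating the Cauchy--Schwarz inequality gives
\[
\|\hat G[F]\|\le\|[F]\|\limsup_{q\to\infty}\la[F],(\hat G^*\hat G)^q[F]\ra^{1/2q}.
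\]
The inner product is a Euclidean expectation containing $2q$ copies of $G$ or its reflection, in consecutive strips. Each lattice square meets a bounded number of their factors. By (F3), the expectation is at most $C_FC^{2q}$. So $\hat G$ is well defined, and $\|\hat G\|\le C$ independently of $h$, $T$ and the $\zeta_j$.

\subsection{Continuation in the time gaps}

Order the times of $\zeta_1,\dots,\zeta_{n+r}$, and let $v_l\geq0$ be the gaps between consecutive times. Choose a set $\mathcal L$ of gaps. Hold the other gaps and all spatial positions fixed. Let $D$ be the sum of those other gaps and the diameter of the set of spatial positions.

If $v_l\geq1$ for $l\in\mathcal L$, then every moment entering the cumulant $\cS$ has the form
\[
\la\Omega,\hat G_0e^{-(v_{l_1}-1)H}\hat G_1e^{-(v_{l_2}-1)H}\cdots\Omega\ra .
\]
So $\cS$ extends to a uniformly bounded holomorphic function on $\{\Re v_l>1:l\in\mathcal L\}$. For real gaps, (F4) bounds it by $Ce^{-\gamma D}$. The two-constants theorem in a quadrant, applied to one variable at a time, gives
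\[
|\cS|\le C\exp\Big(-\gamma D\prod_{l\in\mathcal L}\Big(1-\frac2\pi|\arg(v_l-1)|\Big)\Big).
\]
When $\Re v_l\geq2$, the $l$th factor is $\gtrsim|v_l|^{-1}$. In that region, for every $M$,
\begin{equation}\label{eq:two}
|\cS|\le C_M\la D\ra^{-M}\prod_{l\in\mathcal L}|v_l|^M .
\end{equation}

\subsection{Continuation of the derivatives}

Suppose that $s_j=\theta_{j+1}-\theta_j>6$ for $1\le j<n$. Call a gap inside $[\theta_1,\theta_n]$ \emph{long} if it exceeds $2$, and \emph{short} otherwise. Split the integral \eqref{eq:deriv} into finitely many pieces, according to the order of the times and the set $\mathcal L$ of long gaps.

The interval $[\theta_j,\theta_{j+1}]$ contains at most three gaps, so its set $\mathcal L_j$ of long gaps is nonempty. Let $\sigma_j$ be the sum of its short gaps. Then $\sigma_j+2|\mathcal L_j|\le6$. Parametrize the long gaps by
\[
v_l=2+\mu_l\,(s_j-\sigma_j-2|\mathcal L_j|),\qquad l\in\mathcal L_j,
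\]
with $(\mu_l)_{l\in\mathcal L_j}$ in the standard simplex. The Jacobian is $\prod_j(s_j-\sigma_j-2|\mathcal L_j|)^{|\mathcal L_j|-1}$.

The variables of integration are now the $\mu_l$, the short gaps, the gaps outside $[\theta_1,\theta_n]$, and the added spatial positions. Their range does not depend on $s$. If $\Re s_j>6$ for all $j$, then $\Re v_l\geq2$, and \eqref{eq:two} applies. It follows that $\partial_h^r\cS(\zeta_1,\dots,\zeta_n)$ has a holomorphic extension $\cS_r$ to this region. For every $M$ there is an $M'$ such that
\begin{equation}\label{eq:Sr}
|\cS_r|\le C_M\la s\ra^{M'}\la\diam\{x_1,\dots,x_n\}\ra^{-M}.
\end{equation}

For real $s$, the $\cS_r$ are continuous in $h$, and $\cS_r(h)-\cS_r(0)=\int_0^h\cS_{r+1}$ for $r=0,1$. By \eqref{eq:deriv}, $\cS_1|_{h=0}$ is linear in the interaction. Vitali's theorem and the identity theorem extend these statements to complex $s$.

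\subsection{Recovering the Wightman functions}

Put $\theta_j=7j-it_j$ with $t_j$ real, so that $\Re s_j=7$. Let $\tilde W^T$ be the truncated vacuum expectation of $\tilde\Phi_{k_1}\cdots\tilde\Phi_{k_n}$. By (F1),
\[
\cS_0=\int\tilde W^T\prod_{j=1}^ne^{it_j\tau_j-ix_j\xi_j}\,e^{-7j\tau_j}\rho(\tau_j,\xi_j)\,d\tau\,d\xi,\qquad
\rho=\frac{\sinh(\tau/2)}{\tau/2}\cdot\frac{\sin(\xi/2)}{\xi/2}.
\]
The factor $\rho$ comes from the unit squares, and has no zeros in $|\xi|\le1$. So there are Schwartz functions $f_j$ with $\int e^{it\tau-iy\xi}f_j\,dt\,dy=e^{7j\tau}b_j/\rho$. Then
\[
W^T(x)=\int\cS_0\big((7j-it_j,\ x_j+y_j)_{j=1}^n\big)\prod_{j=1}^nf_j(t_j,y_j)\,dt\,dy .
\]
The $f_j$ depend neither on $h$ nor on the interaction, and their seminorms are controlled by those of the $b_j$. Proposition \ref{prop:cluster} now follows from \eqref{eq:Sr} and dominated convergence.\qed

\end{document}
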